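\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{open}{Open Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\last}{\operatorname{end}}

\title{Polynomial Communication Lower Bounds for Cake Cutting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many bits players with additive valuations must exchange to divide a cake fairly up to an error $\epsilon$. Br\^anzei and Nisan sorted such problems into ``easy'', ``medium'' and ``hard'' classes, proved that the first two differ, and asked whether the last two do. We show that they do. Finding an $\epsilon$-perfect allocation with the minimum number of cuts requires $\epsilon^{-1/2}/\mathrm{polylog}(\epsilon^{-1})$ bits for every $n\ge3$ players, even with randomization, whereas polylogarithmic communication suffices for two. The same bound holds for connected $\epsilon$-envy-free allocation among $n\ge7$ players. Both bounds carry over to Robertson--Webb queries, where the second improves a recent bound of $\Omega(\epsilon^{-1/3})$.
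\end{abstract}

\section{Introduction}

How to share a resource among people who value its parts differently is one of the oldest questions of economics. Its standard model, going back to Steinhaus \cite{Ste48}, is cake cutting: the resource is an interval, and each of $n$ players holds a private probability measure on it. Topological arguments show that very fair divisions exist with few cuts \cite{Str80,Alo87}. They do not say how much the players must disclose to find one.

This has been studied in three models. In the Robertson--Webb (RW) model \cite{RW98}, a mediator asks players to evaluate intervals or to cut off prescribed values. In a moving knife procedure, such as Austin's \cite{Aus82}, knives slide along the cake until a stopping condition holds. In the communication model of Br\^anzei and Nisan \cite{BN19}, a player may send any function of its valuation, and the cost is the number of bits. The last model simulates the other two with polylogarithmic overhead, so lower bounds in it are the strongest.

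Fix $n$ and let the error $\epsilon$ tend to zero. Br\^anzei and Nisan call a problem \emph{easy} if it can be solved in constantly many rounds of polylogarithmically many bits, and \emph{medium} if the total communication is polylogarithmic. Their main theorem is that perfect and equitable allocation for two players, with the minimum number of cuts, need $\Omega(\log\epsilon^{-1}/\log\log\epsilon^{-1})$ such rounds. These medium problems are therefore not easy. Their main open problem is to show that some fairness notion is \emph{hard}, that is, not even medium. They propose perfect allocation and connected envy-free allocation as candidates.

Polynomial lower bounds have since been found in neighboring settings. Hollender and Rubinstein \cite{HR23} proved one for the communication complexity of connected envy-free allocation among four players, but with non-monotone valuations, which are not measures. There are query lower bounds for three non-additive players, for consensus halving \cite{DFH22} and for envy-freeness \cite{HMR26}. For additive valuations, connected envy-free allocation turned out to be medium for four players \cite{HR23} and for five \cite{MS26,FHLT26}, while Mackenzie and Suzuki \cite{MS26} showed that seven players need $\Omega(\epsilon^{-1/3})$ RW queries. A query bound does not imply a communication bound, since a player can inspect its own valuation for free. To our knowledge, no superlogarithmic communication bound was known for additive valuations, and for perfect allocation none was known even in the RW model \cite{PW17,BN22}.

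\subsection{Our Results}

\begin{definition}
A partition $A_1,\ldots,A_k$ of the cake is \emph{$\epsilon$-perfect} if $|v_i(A_j)-1/k|\le\epsilon$ for every player $i$ and piece $j$. An \emph{allocation} is a partition with $k=n$ in which player $i$ receives $A_i$. It is \emph{$\epsilon$-envy-free} if $v_i(A_i)\ge v_i(A_j)-\epsilon$ for all $i,j$, and \emph{connected} if each $A_i$ is an interval.
\end{definition}

A perfect partition always exists with $n(k-1)$ cuts, and this number is necessary in the worst case \cite{Alo87}. Our main result separates the hard class from the medium class.

\begin{theorem}\label{thm:perfect}
Fix $n\ge3$ and $k\ge2$. Every deterministic or randomized protocol for $n$ players that finds an $\epsilon$-perfect partition into $k$ pieces with at most $n(k-1)+\lfloor n/3\rfloor-1$ cuts uses $\Omega(\epsilon^{-1/2}/\log^{21}\epsilon^{-1})$ bits of communication.
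\end{theorem}

The case $k=n$ is perfect allocation, and the case $k=2$ is consensus halving. Two players can find an $\epsilon$-perfect allocation with two cuts using $O(\log^2\epsilon^{-1})$ bits \cite{BN19}, so three is exactly the number of players at which the problem becomes hard. The second candidate becomes hard as well.

\begin{theorem}\label{thm:ef}
Fix $n\ge7$. Every deterministic or randomized protocol that finds a connected $\epsilon$-envy-free allocation among $n$ players uses $\Omega(\epsilon^{-1/2}/\log^{21}\epsilon^{-1})$ bits of communication.
\end{theorem}

Both theorems hold for additive valuations with bounded densities, with no restriction on rounds. In particular, if each round has polylogarithmically many bits, then $\epsilon^{-1/2+o(1)}$ rounds are needed.

\begin{corollary}\label{cor:other}
Both problems require $\Omega(\epsilon^{-1/2}/\log^{22}\epsilon^{-1})$ queries in the RW model, even with randomization. Neither is solved by a moving knife protocol with constantly many steps, in the sense of \cite{BN19}.
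\end{corollary}

The query bounds are proved along with the theorems. The last assertion follows because such a moving knife protocol can be simulated to error $\epsilon$ with $O(\log^2\epsilon^{-1})$ bits \cite{BN19}.

\medskip
Both proofs go through a discrete problem, the \emph{trail problem}, which asks for the end of a hidden path. We write the path into the valuations so that any fair division shows where it ends. We then distort the cake by a random reparametrization that no player knows. Fairness is unaffected, but a single player can no longer tell the path from the distortion. This works only if the encoding tolerates noise within a polylogarithmic factor of the signal, and Section~\ref{sec:equations} gives an encoding that does.

Several ingredients come from earlier work. Hidden paths go back to Aldous \cite{Ald83}. Hollender, Maystre and Risse \cite{HMR26} encoded a path by two planar curves, and Mackenzie and Suzuki \cite{MS26} encoded two curves by seven additive players. Our equations are a variant of the two-curve problem, with a third term that provides the noise tolerance. Our envy-free instance follows \cite{MS26} in letting players compare two pieces each around a cycle and summing the comparisons. They credit this device to Kawase, Roy and Sanpui; see also \cite{Str08}. The lower bound for the trail problem is modeled on the gap-$\ell_\infty$ and cut-and-paste arguments of \cite{BJKS04,Jay09} and uses the Fisher information bound of \cite{BHO20}. Its passage through a broken path is in the spirit of critical block sensitivity \cite{GP18,GR18}. We prove all of these steps in the form we need.

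\section{Model and Preliminaries}

Each player knows its own valuation, a probability measure on $[0,1]$ with density at most $D$, where $D$ is a sufficiently large constant depending on $n$. Pieces are finite unions of intervals. The players write bits on a shared blackboard and may use public coins. The output is determined by the blackboard and the coins, and must be correct with probability at least $2/3$ on every input. The cost is the worst-case number of bits.

We describe a valuation by its cumulative function $V$, which gives $[\xi,\xi']$ the \emph{weight} $V(\xi')-V(\xi)$. We use the same word when $V$ is not monotone. It is convenient to let the length of the cake and its total weights be constants other than $1$. Rescaling changes errors and densities only by constant factors.

Hidden constants depend only on $n$ and $k$. All other parameters depend on one large integer $\ell$, and $o(1)$ refers to $\ell\to\infty$:
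\[
m=2^\ell,\qquad T=\lfloor m/\ell^{10}\rfloor,\qquad K=\ell^4,\qquad N=10(T\ell+1)m,
\]
\[
\gamma=\frac1{N\ell},\qquad \eta=\ell^{-7},\qquad \delta=\gamma\eta\ell^{-2}=\Theta\Big(\frac1{\ell m^2}\Big).
\]
For $L>0$, let $\tau_L$ be the odd function that equals $u$ on $[0,L]$, then decreases with slope $-1/(5n)$ until it reaches zero, and stays zero. Thus $u-\tau_L(u)$ vanishes for $|u|\le L$. Otherwise it has the sign of $u$ and absolute value at least $|u|-L$. We write $[\mathcal A]$ for the indicator of a condition $\mathcal A$.

\section{The Trail Problem}

We use $T$ consecutive copies of the butterfly graph. The vertices are the pairs $(j,\rho)$ with $0\le j\le T\ell$ and $0\le\rho<m$. There is an edge from $(j,\rho)$ to $(j+1,\rho')$ when $\rho$ and $\rho'$ agree in all binary digits except possibly digit $j\bmod\ell$. Let $\mathcal E$ be the set of edges.

We identify $(j,\rho)$ with the integer $10(jm+\rho)\in[0,N-10]$. The \emph{length} of an edge $(s,s')$ is $s'-s$. There are only $2\ell+1$ lengths, $d_1<\cdots<d_{2\ell+1}$, all of them multiples of $10$ in $[5m,15m]$. A \emph{trail} is a directed path that starts at $0$ and has at least one edge. We identify it with its indicator vector $\chi\in\{0,1\}^{\mathcal E}$ and write $\last(\chi)$ for its last vertex.

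\begin{definition}
In the \emph{trail problem} for $n\ge2$ players, player $i$ gets vectors $X_i^1,\ldots,X_i^n\in\mathbb Z^{\mathcal E}$ with entries in $[-\ell^7,\ell^7]$. It is promised that for some trail $\chi$ and some \emph{masks} $R^1,\ldots,R^n\in\R^{\mathcal E}$,
\[
\big\|X_i^p-R^p-[i=p]\,K\chi\big\|_\infty\le\ell\qquad\text{for all }i,p.
\]
The goal is to output $\last(\chi)$.
\end{definition}

Since $K>4\ell$, the inputs determine $\chi$. We prove the following in Section~\ref{sec:lower}, after the reductions.

\begin{theorem}\label{thm:trail}
For every fixed $n\ge2$, the randomized communication complexity of the trail problem is $\Omega(m/\ell^{20})$.
\end{theorem}

\subsection{Two Equations for the End of a Trail}\label{sec:equations}

Let $\Lambda^-$ be the function that interpolates linearly between the values $0,2,0$ at $-3,-2,2$ and vanishes elsewhere. Put $\Lambda^+(t)=\Lambda^-(-t)$ and $\Lambda=\Lambda^-+\Lambda^+$. Then $\Lambda$ is a trapezoid, equal to $2$ on $[-2,2]$ and to $0$ outside $[-3,3]$. To an edge $(s,s')$ of length $d_i$ we attach four functions:
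\[
a(x)=\Lambda(x-s'),\quad \hat a(x)=2i\,\Lambda^-(x-s'),\quad
b(y)=\Lambda(y-s),\quad \hat b(y)=2i\,\Lambda^+(y-s).
\]
Extending linearly defines $f[X]$ for each $f\in\{a,\hat a,b,\hat b\}$ and $X\in\R^{\mathcal E}$. This function is supported in $[-3,N-7]$, and at most two edges contribute at any point. Hence
\begin{equation}\label{eq:size}
\text{the values and the slopes of $f[X]$ are }O(\ell\,\|X\|_\infty).
\end{equation}

We also use two public functions. On $[-5N,5N]$, let $g(y)=\max(-1,\min(1,1+y))$. On the same interval, let $h$ start at $-1$, rise linearly by $2$ on $[2,3]$ and on each $[d_i-3,d_i-2]$, rise linearly by $20\ell$ on $[N-1,N]$, and be constant elsewhere. Both functions return linearly to zero at $\pm6N$ and vanish beyond. Given a trail $\chi$, we abbreviate $f[\chi]$ to $f$ and set
\[
G=g(y)-a(x)-b(y),\qquad H=h(z)-\hat a(x)-\hat b(y).
\]
The next lemma says that $G=H=0$, with $z=x-y$, can hold only near the end of the trail. The terms $\alpha,\beta$ account for boundary effects.

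\begin{lemma}\label{lem:equations}
Suppose that $|y|,|z|\le5N$, that $|x-y-z|\le1$, and that $|G+\alpha|$ and $|H+\beta|$ are at most $1/(20\ell)$. Suppose also that $\alpha\ne0$ only if $|y|>N$ and $\alpha y>0$, and that $\beta\ne0$ only if $|z|>N$ and $\beta z>0$. Then $|y-\last(\chi)|\le2$.
\end{lemma}

\begin{proof}
We have $0\le a\le2$ and $0\le\hat a\le(4\ell+2)a$, and likewise for $b,\hat b$. If $z\le2$ then $H\le-1$ and $\beta\le0$. If $z>N$ then $H\ge1$ and $\beta\ge0$. So $2<z\le N$, which gives $\beta=0$ and $x>y$. Similarly, $y\le2$ gives $G\le-1$ and $\alpha\le0$, while $y>N$ gives $G=1$ and $\alpha\ge0$. So $2<y\le N$, $\alpha=0$, and
\[
a(x)+b(y)=1-G<2.
\]

Assume that $|y-\last(\chi)|>2$. Every vertex of the trail except $0$ is the head of an edge, and every vertex except the last is the tail of one. Since $a(x),b(y)<2$ and $x>2$, both $x$ and $y$ are at distance more than $2$ from all vertices of the trail. Let $\sigma=1$ if some vertex of the trail lies between $y$ and $x$, and $\sigma=-1$ otherwise. We claim that
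\begin{equation}\label{eq:walls}
\sigma\big(h(z)a(x)-\hat a(x)\big)\ge a(x),\qquad
\sigma\big(h(z)b(y)-\hat b(y)\big)\ge b(y).
\end{equation}
The first inequality is trivial if $a(x)=0$, and the second if $b(y)=0$. Otherwise there is an edge $(s,s')$ of the trail, of length $d_i$, for which one of the following holds.
\begin{itemize}
\item $x\in(s'+2,s'+3)$, so $\hat a(x)=0$. If $\sigma=1$ then $y<s'-2$, and otherwise $y>s'+2$.
\item $y\in(s-3,s-2)$, so $\hat b(y)=0$. If $\sigma=1$ then $x>s+2$, and otherwise $x<s-2$.
\item $x\in(s'-3,s'-2)$, so $\hat a(x)=2i\,a(x)$. If $\sigma=1$ then $y<s-2$, and otherwise $y>s+2$.
\item $y\in(s+2,s+3)$, so $\hat b(y)=2i\,b(y)$. If $\sigma=1$ then $x>s'+2$, and otherwise $x<s'-2$.
\end{itemize}
In the first two cases, $\sigma=1$ gives $z>3$ and $\sigma=-1$ gives $z<2$, so $\sigma h(z)\ge1$. In the last two, $\sigma=1$ gives $z>d_i-2$ and $\sigma=-1$ gives $z<d_i-3$, so $\sigma(h(z)-2i)\ge1$. This proves \eqref{eq:walls}.

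Adding the two inequalities gives $\sigma(H-h(z)G)\ge1-G$. But $|h(z)|\le|H|+\hat a(x)+\hat b(y)\le8\ell+5$. So the left side is at most $(8\ell+6)/(20\ell)\le0.7$, while the right side is at least $0.95$, a contradiction.
\end{proof}

\subsection{A General Simulation}

We now show that it suffices to design valuations that depend openly on the trail. The players can imitate them without knowing it.

\begin{definition}
An \emph{encoding} gives, for every large $\ell$ and every trail $\chi$, cumulative functions $V_1^\chi,\ldots,V_n^\chi$ of the following form. Each $V_i^\chi$ is the sum of a public piecewise linear function $\bar V_i$, with slopes between two positive constants, and $O(1)$ \emph{signals}
\[
\psi[\chi](\xi)=c\,\gamma\eta\;f[\chi]\Big(\frac{\xi-\zeta}{c'\gamma}\Big),\qquad f\in\{a,\hat a,b,\hat b\}.
\]
Here $c$ and $c'\ne0$ are constants and $\zeta$ is a fixed interior point of the cake. On the \emph{window} $\zeta+c'\gamma[-4,N]$ of each of its signals $\psi$, the function $\bar V_i$ must have slope $s_\psi+O(\eta\ell)$ for a constant $s_\psi>0$.
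\end{definition}

\begin{lemma}\label{lem:simulation}
Fix an encoding. On an input to the trail problem with trail $\chi$, each player $i$ can construct without communication a function $\tilde V_i$, with slopes between two positive constants, such that
\[
\|\tilde V_i-V_i^\chi\circ\theta\|_\infty=O(\delta).
\]
Here $\theta$ is an increasing bijection of the cake, the same for all players, that moves each point by $o(\gamma)$. Every RW query to $\tilde V_i$ can be answered exactly with $O(\ell)$ bits.
\end{lemma}

\begin{proof}
Let $p(\psi)$ be the player to whom the signal $\psi$ belongs. Summing over the signals of all players, define
\[
\theta_i=\mathrm{id}+\sum_\psi\frac{\psi[X_i^{p(\psi)}/K]}{s_\psi},\qquad
\theta=\mathrm{id}+\sum_\psi\frac{\psi[R^{p(\psi)}/K]}{s_\psi},\qquad
\tilde V_i=\bar V_i\circ\theta_i .
\]
By \eqref{eq:size}, both sums have values $O(\gamma\ell^{-3})$ and slopes $O(\ell^{-3})$. They vanish near the ends of the cake. This proves the claims about $\theta$ and about the slopes of $\tilde V_i$. The promise and \eqref{eq:size} give
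\[
\theta_i=\theta+\sum_{p(\psi)=i}\frac{\psi[\chi]}{s_\psi}+O(\gamma\eta\ell^2/K),
\]
and the error term is $O(\delta)$. If $\psi[\chi](\xi)\ne0$, then $\theta(\xi)$ and $\theta_i(\xi)$ lie in the window of $\psi$. Therefore
\[
\tilde V_i=\bar V_i\circ\theta+\sum_{p(\psi)=i}\psi[\chi]+O(\delta+\gamma\eta^2\ell^2).
\]
Finally, $\psi[\chi]$ has slopes $O(\eta\ell)$, so it differs from $\psi[\chi]\circ\theta$ by $O(\eta\ell\cdot\gamma\ell^{-3})$. All these errors are $O(\delta)$.

The map $\theta_i$ has $O(N)$ public breakpoints, and each of its linear segments is determined by $O(1)$ input entries. To answer a query, the player names the segments containing the endpoints of the relevant interval and sends those entries.
\end{proof}

Say that a partition \emph{locates} $\chi$ if one of its cuts is at $\zeta+c'\gamma y$ with $|y-\last(\chi)|\le2$. The index of that cut and the constants $\zeta$ and $c'\ne0$ may depend only on the left-to-right sequence of the pieces.

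\begin{proposition}\label{prop:lift}
Consider the task of finding an $\epsilon$-perfect partition with a given constant bound on the cuts, or a connected $\epsilon$-envy-free allocation. Suppose there is an encoding for which every solution with error $O(\delta)$ locates $\chi$, once $\ell$ is large. Then the task requires $\Omega(\epsilon^{-1/2}/\log^{21}\epsilon^{-1})$ bits and $\Omega(\epsilon^{-1/2}/\log^{22}\epsilon^{-1})$ RW queries.
\end{proposition}

\begin{proof}
Take the largest $\ell$ with $\delta\ge\epsilon$, so that $\ell m^2=\Theta(\epsilon^{-1})$. Given an input to the trail problem, the players run the protocol on $\tilde V_1,\ldots,\tilde V_n$. Applying $\theta$ to the cuts of a correct output gives a solution with error $O(\delta)$ for $V_1^\chi,\ldots,V_n^\chi$. This solution locates $\chi$, and its cuts are within $o(\gamma)$ of the announced ones. The players thus learn $\last(\chi)$ up to $2+o(1)$, and round to a multiple of $10$. Theorem~\ref{thm:trail} gives the first bound, and the last sentence of Lemma~\ref{lem:simulation} gives the second.
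\end{proof}

\section{Perfect Cake Cutting}

The main case is that of three players and $3(k-1)$ cuts. We refer to the $k$ pieces as \emph{colors}. The protocol is free to choose the order of the colors, and this order determines which cuts interact. We first arrange that the position of a cut identifies the relevant part of the order. We can then embed the two equations separately for each possibility.

\subsection{Patterns and Frames}

The cake is $[0,3]$, with \emph{blocks} $B_p=[p,p+1]$ for $p=0,1,2$. Consider functions
\[
F_p(\xi)=\big|[0,\xi]\cap B_p\big|+\phi_p(\xi),
\]
where $\phi_p$ is piecewise linear, vanishes at $0$ and $3$, and has slopes of absolute value less than $1/(10k^2)$. Thus $3k\|\phi_p\|_\infty\le0.45/k$. A partition is \emph{$\nu$-balanced} if every color has $F_p$-weight within $\nu$ of $1/k$, for each $p$.

A \emph{pattern} is the sequence of colors of a partition with $3(k-1)$ cuts in which every color appears in every block. Such a partition has $k-1$ cuts inside each block. We index the $j$th cut in $B_p$ by $e=(p,j)$ and let $S_e$ be the set of the first $j$ colors in $B_p$. For a pattern $\pi$, define
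\[
M^\pi_{ee'}=[\text{the color just left of $e'$ is in }S_e]-[\text{the color just right of $e'$ is in }S_e].
\]
We say that $e$ \emph{hears} $e'$ if $M^\pi_{ee'}\ne0$. For cuts in the same block, $M^\pi_{ee'}=[e=e']$. If the cuts are at positions $\xi_{e'}$, then the weight of the colors in $S_e$ under a function $W$ is
\begin{equation}\label{eq:weight}
\sum_{e'}M^\pi_{ee'}W(\xi_{e'})+[\text{last color}\in S_e]\,W(3)-[\text{first color}\in S_e]\,W(0).
\end{equation}

\begin{lemma}\label{lem:sites}
Each pattern $\pi$ has a unique $0$-balanced partition. Its cuts $\xi^\pi_e$ satisfy $|\xi^\pi_{(p,j)}-p-j/k|\le0.45/k$. If $\nu\le1/(2k)$, then every $\nu$-balanced partition with at most $3(k-1)$ cuts has exactly that many, follows some pattern $\pi$, and has each cut $e$ within $2k\nu$ of $\xi^\pi_e$.
\end{lemma}

\begin{proof}
By \eqref{eq:weight}, a partition with pattern $\pi$ is $0$-balanced exactly when
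\begin{equation}\label{eq:fixed}
\xi_e=p+\frac jk-\sum_{e'}M^\pi_{ee'}\phi_p(\xi_{e'})\qquad\text{for all }e=(p,j).
\end{equation}
The right side is within $0.45/k$ of $p+j/k$, and it is a contraction in the maximum norm with constant less than $1/2$. This proves the first two claims.

Now take a $\nu$-balanced partition with at most $3(k-1)$ cuts. Each color has $\phi_p$-weight at most $0.45/k$, so it has positive length in each $B_p$. Hence the partition follows a pattern. It satisfies \eqref{eq:fixed} up to an error $k\nu$, and the contraction bound gives the last claim.
\end{proof}

We call the points $\xi^\pi_e$ \emph{sites}. Sites with different indices $e$ are distinct. We call $(F_0,F_1,F_2)$ a \emph{frame} if all the $\phi_p$ are constant in a neighborhood of every site.

\begin{lemma}\label{lem:frame}
There is a frame with the following property. Whenever $\xi^\pi_e=\xi^{\pi'}_e$, the matrices $M^\pi$ and $M^{\pi'}$ have the same row $e$, and $\xi^\pi_{e'}=\xi^{\pi'}_{e'}$ for every $e'$ that $e$ hears.
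\end{lemma}

\begin{proof}
Taking all $\phi_p=0$ gives a frame, and there are finitely many patterns. Choose a frame with as many distinct sites as possible. Suppose the property fails at a cut $e$ in $B_p$. After possibly exchanging $\pi$ and $\pi'$, there is a cut $e'$ with
\[
M^\pi_{ee'}\ne0\qquad\text{and}\qquad(M^\pi_{ee'},\xi^\pi_{e'})\ne(M^{\pi'}_{ee'},\xi^{\pi'}_{e'}).
\]
Let $\zeta=\xi^\pi_{e'}$. Take a piecewise linear bump that is $1$ near $\zeta$ and $0$ near all other sites and near the ends of the cake. Add $t$ times this bump to $\phi_p$, for a small $t>0$.

The slope condition still holds. For every pattern $\pi''$, the new system \eqref{eq:fixed} is solved by moving each cut $e''$ in $B_p$ by $-tM^{\pi''}_{e''e'}[\xi^{\pi''}_{e'}=\zeta]$ and leaving the other cuts in place. For small $t$ we thus have a frame again, and distinct sites remain distinct. But $\xi^\pi_e$ and $\xi^{\pi'}_e$ move by different amounts, contradicting maximality.
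\end{proof}

Fix such a frame. It depends only on $k$. Next we select the cuts that will carry the variables $x,y,z$, and one more that carries a copy $w$ of $y$.

\begin{lemma}\label{lem:four}
Let $e_x=(0,1)$. Every pattern has cuts $e_y,e_z$, one in $B_1$ and the other in $B_2$, and a cut $e_w$, such that:
\begin{enumerate}
\item $e_x$ hears $e_y$ and $e_z$, both of these hear $e_x$, and $e_z$ hears $e_w$;
\item either $e_w=e_y$, or $e_w$ lies in $B_0$, hears $e_y$, and does not hear $e_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Name the colors $1,\ldots,k$ in their order in $B_0$. In each of $B_1$ and $B_2$, take the cut that bounds color $1$ on the side facing color $2$. It is heard by $e_x$ because it borders color $1$. It hears $e_x$ because it separates $1$ from $2$ in its block. Call these two cuts $e_y,e_z$, named so that the colors $c_y,c_z$ on their other sides satisfy $c_y\ge c_z$.

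If $e_z$ hears $e_y$, take $e_w=e_y$. Otherwise $c_y$ is on the same side of $e_z$ as color $1$, in the block of $e_z$. So $e_z$ separates $c_z$ from $c_y$, and hence it separates $j$ from $j+1$ for some $c_z\le j<c_y$. Then $e_w=(0,j)$ has the required properties.
\end{proof}

Put two patterns in the same \emph{class} if they have the same site for $e_x$. In each class choose one pattern and apply Lemma~\ref{lem:four} to it. Each of the chosen cuts can be reached from each of the others by following the relation ``hears''. By Lemma~\ref{lem:frame}, all patterns in the class have the same sites and the same rows of $M$ for these cuts, and no pattern outside the class uses any of these sites.

\subsection{The Encoding}

\begin{lemma}\label{lem:perfect}
There is an encoding for three players such that, for large $\ell$, every $O(\delta)$-perfect partition into $k$ pieces with at most $3(k-1)$ cuts has exactly that many cuts and locates $\chi$.
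\end{lemma}

\begin{proof}
The three valuations are
\[
V=F_0+F_1+F_2,\qquad V+\Phi_1,\qquad V+\Phi_2,
\]
where $\Phi_1,\Phi_2$ are obtained from $F_1,F_2$ by the following additions, made for every class.

Define signs $\sigma_x=-1$, $\sigma_y=M_{e_xe_y}$ and $\sigma_z=M_{e_xe_z}$. Let $\sigma_w=\sigma_y$ if $e_w=e_y$, and $\sigma_w=-M_{e_we_y}\sigma_y$ otherwise. Near the site of $e_x$, use the coordinate $x$ for which the displacement from the site is $\gamma\sigma_xx$. Define $y,z,w$ in the same way. Let $B_p$ and $B_q$ be the blocks of $e_y$ and $e_z$. The additions are:
\[
\begin{array}{lll}
\text{to }\Phi_p: & \gamma\sigma_y\big(-\tau_N(y)+\eta g(y)-\eta b(y)\big) & \text{at the site of }e_y,\\
 & -\gamma\eta\,\sigma_yM_{e_ye_x}\,a(x) & \text{at the site of }e_x;\\[3pt]
\text{to }\Phi_q: & \gamma\sigma_z\big(-\tau_N(z)+\eta h(z)\big) & \text{at the site of }e_z,\\
 & -\gamma\eta\,\sigma_zM_{e_ze_x}\,\hat a(x) & \text{at the site of }e_x,\\
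 & -\gamma\eta\,\sigma_zM_{e_ze_w}\,\hat b(w) & \text{at the site of }e_w.
\end{array}
\]
Each addition has size $O(1/\ell)$ and is supported within $O(1/\ell)$ of its site. The public parts of the valuations have slopes in $[1/2,3]$, and slope $1+O(\eta)$ on the windows of their signals. So this is an encoding.

An $O(\delta)$-perfect partition gives every color its equal share of $V$, $\Phi_1$ and $\Phi_2$, up to $O(\delta)$. It is therefore $o(1)$-balanced for the frame. By Lemma~\ref{lem:sites}, it follows a pattern $\pi$ and its cuts are $\xi^\pi_e+u_e$ with $u_e=o(1)$. Only the additions for the class of $\pi$ affect these cuts.

Compare this partition with the $0$-balanced one, using \eqref{eq:weight}. Since the $\phi$'s are constant near the sites, for every cut $e$ and for $t=1,2$ we get
\begin{align}
\sum_{e'}M_{ee'}\,u_{e'}&=O(\delta),\label{eq:rowV}\\
\sum_{e'}M_{ee'}\Big([e'\text{ is in }B_t]\,u_{e'}+(\Phi_t-F_t)(\xi^\pi_{e'}+u_{e'})\Big)&=O(\delta).\label{eq:rowPhi}
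\end{align}
If $e$ lies in $B_t$ and is neither $e_y$ nor $e_z$, then \eqref{eq:rowPhi} gives $u_e=O(\gamma\eta\ell)$, because $e$ hears no other cut of $B_t$. Now apply \eqref{eq:rowV} to $e_x$, and also to $e_w$ if it differs from $e_y$. This yields
\[
x=y+z+O(\eta\ell),\qquad w=y+O(\eta\ell).
\]
In particular, $\hat b(w)=\hat b(y)+O(\eta\ell^2)$. Finally, apply \eqref{eq:rowPhi} with $(e,t)=(e_y,p)$ and $(e_z,q)$, and divide by $\gamma\eta\sigma_y$ and $\gamma\eta\sigma_z$ respectively:
\[
G+\frac{y-\tau_N(y)}\eta=O(\ell^{-2}),\qquad H+\frac{z-\tau_N(z)}\eta=O(\ell^{-2}).
\]
Since $G,H=O(\ell)$, we have $|y|,|z|\le N+1$. Lemma~\ref{lem:equations} gives $|y-\last(\chi)|\le2$, so the cut $e_y$ locates $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
For $n=3$, combine Lemma~\ref{lem:perfect} with Proposition~\ref{prop:lift}. The hard instances so obtained have no $\epsilon$-perfect partition with fewer than $3(k-1)$ cuts.

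For general $n$, place $\lfloor n/3\rfloor$ copies of the same hard instance on disjoint intervals, each with its own three players. Give each remaining player the uniform measure on a further interval of its own. The three original players can simulate all $n$. An $\epsilon$-perfect partition has at least $3(k-1)$ cuts inside each copy and at least $k-1$ inside each further interval. There are fewer than $\lfloor n/3\rfloor$ cuts to spare, so some copy receives exactly $3(k-1)$. That copy solves the original instance. The same argument applies to RW queries.
\end{proof}

\section{Envy-Free Cake Cutting}

Theorem~\ref{thm:ef} follows from Proposition~\ref{prop:lift} and the next lemma.

\begin{lemma}
For every $n\ge7$ there is an encoding such that, for large $\ell$, every connected $O(\delta)$-envy-free allocation locates $\chi$.
\end{lemma}

\begin{proof}
The cake is $[0,n]$. Let $i^+$ be the successor of $i$ in the cyclic order
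\[
(2,6,1,3,4,5,7,8,\ldots,n).
\]
Every player starts from Lebesgue measure. Player $i$ also gets a bonus $\mu=1/(100n)$ on each of the unit intervals $[i-1,i]$ and $[i^+-1,i^+]$, spread uniformly over the middle third. We then add the following functions to the cumulative valuations. Here $u$ is the displacement from the indicated point and $r=\ell^{-1/2}$.
\[
\begin{array}{c|c|l}
\text{point}&\text{players}&\text{function added}\\\hline
1&1,\,6&-\frac13\tau_r(u)\\[2pt]
6&5,\,7&\big(\frac23(n-6)-1\big)\tau_r(u)\\[2pt]
2&1,\,3,\,n,\,2&\tau_{6\gamma N}(u)\text{ times }1,\,11,\,4,\,14\text{ respectively}\\[2pt]
5&5,\,4,\,6,\,2&\tau_{3\gamma N}(u)\text{ times }1,\,11,\,4,\,14\text{ respectively}
\end{array}
\]
All slopes remain bounded and at least $1/2$.

For a connected allocation, let $I_1,\ldots,I_n$ be the intervals from left to right. Write the $j$th cut as $j+u_j$, with $u_0=u_n=0$, and set
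\[
E_i=v_i(I_i)-v_i(I_{i^+}),\qquad u_2=2\gamma x,\quad u_5=-3\gamma y,\quad u_1=18\gamma z.
\]
When all $|u_j|<1/3$ we have $\sum_iE_i=0$. Indeed, the lengths telescope, the bonuses cancel within each $E_i$, and each row of the table cancels (in the last two, $1-11-4+14=0$).

It remains to add the terms that carry the trail. Define
\begin{gather*}
\kappa_1=(23,-7),\qquad\kappa_3=(13,3),\qquad\kappa_4=(3,13),\qquad\kappa_5=(-7,23),\\
\kappa_6=(-10,-22),\qquad\kappa_n=(-22,-10),
\end{gather*}
and $\kappa_i=0$ for the other players. Associate with cuts $1,2,5$ the pairs of players $\{6,n\}$, $\{1,3\}$, $\{4,5\}$. If $i$ belongs to the pair or $i=2$, then the cumulative value of player $i$ at that cut appears in $E_i$ with coefficient $\pm1$. The two vectors $\kappa_i$ of each pair are linearly independent.

So we can add any $\R^2$-valued function of that cut to $\sum_i\kappa_iE_i$, by giving the two players fixed linear combinations of its coordinates. A third such combination, given to player $2$, restores $\sum_iE_i=0$. We do this with the functions
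\[
\gamma\eta\,(h(z),\,0),\qquad \gamma\eta\,(-\hat a(x),\,a(x)),\qquad \gamma\eta\,(-\hat b(y),\,b(y)-g(y))
\]
at the points $1,2,5$ respectively. We call these additions the \emph{small terms}. They have size $O(\gamma\eta\ell)$ and together contribute $\gamma\eta(H,-G)$. The windows of the signals lie where the relevant $\tau$ is linear, so we have an encoding.

Now consider an $O(\delta)$-envy-free allocation.

\medskip\noindent\emph{All comparisons are tight.}
The value of any interval lies between its length minus $o(1)$ and its length plus $2\mu+o(1)$. Hence the lengths of any two pieces differ by at most $3\mu$, and all $|u_j|<1/3$. It follows that
\[
v_i(I_j)=|I_j|+\mu\,[j\in\{i,i^+\}]+o(1).
\]
Sum over $i$ the inequalities comparing player $i$'s own piece with $I_i$. The lengths cancel, and we find that every player $i$ receives $I_i$ or $I_{i^+}$. If some $i$ receives $I_{i^+}$, then player $i^+$ must receive the next interval in the cyclic order, and so on. So either all $E_i\ge-O(\delta)$ or all $E_i\le O(\delta)$. They sum to zero, so $|E_i|=O(\delta)$ for every $i$.

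\medskip\noindent\emph{The cuts are close to the integers.}
Omit for now the last two rows of the table and the small terms, which are $O(1/\ell)$. Then the two players with a bonus in $I_j$ give it the same value $1+\mu+q_j$. Here $q_j$ is an increasing function of $u_j$ minus an increasing function of $u_{j-1}$, both vanishing at zero and with slopes between positive constants. By the previous step, all $q_j$ agree up to $O(1/\ell)$. They cannot all be positive, as that would give $u_1>0$, $u_2>0$, and eventually $u_n>0$. Likewise they cannot all be negative. So all $q_j=O(1/\ell)$, and by induction all $u_j=O(1/\ell)$. In particular $|u_1|,|u_6|<r$.

\medskip\noindent\emph{The two equations.}
We have $q_7+\cdots+q_n=-\frac23(n-6)u_6$, and $E_i=q_i-q_{i+1}$ for $7\le i<n$. Thus $q_7$ and $q_n$ both equal $-\frac23u_6+O(\delta)$. Put $\bar u_2=\tau_{6\gamma N}(u_2)$ and $\bar u_5=\tau_{3\gamma N}(u_5)$. Apart from the small terms and errors $O(\delta)$,
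\begin{align*}
E_1&=\tfrac23u_1+u_2-u_3+\bar u_2, & E_5&=-u_4+u_5+\tfrac23u_6+\bar u_5,\\
E_3&=-u_2+2u_3-u_4-11\bar u_2, & E_4&=-u_3+2u_4-u_5-11\bar u_5,\\
E_n&=u_1-u_2-\tfrac23u_6-4\bar u_2, & E_6&=-\tfrac23u_1-u_5+u_6-4\bar u_5,\\
E_2&=-u_1+u_2+u_5-u_6+14\bar u_2+14\bar u_5.
\end{align*}
Multiplying by the $\kappa_i$, summing, and restoring the small terms gives
\[
32\,(u_2-\bar u_2,\;u_5-\bar u_5)+\gamma\eta\,(H,-G)=O(\delta).
\]
So $u_2-\bar u_2$ and $u_5-\bar u_5$ are $O(\gamma\eta\ell)$, which implies $|x|\le3N+1$ and $|y|\le N+1$. From $E_2+E_6=O(\delta)$ we then get $u_1=9u_2+6u_5+O(\gamma\eta\ell)$, that is, $z=x-y+o(1)$.

Set $\alpha=-32(u_5-\bar u_5)/(\gamma\eta)$ and $\beta=32(u_2-\bar u_2)/(\gamma\eta)$. Then $G+\alpha$ and $H+\beta$ are $O(\ell^{-2})$. If $\alpha\ne0$, then $|y|>N$ and $\alpha$ has the sign of $y$. If $\beta\ne0$, then $|x|>3N$, so $|z|>N$ and $\beta,x,z$ have the same sign. By Lemma~\ref{lem:equations}, the fifth cut locates $\chi$.
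\end{proof}

\section{The Communication Complexity of the Trail Problem}\label{sec:lower}

We show that a short protocol cannot tell a trail that reaches the last layer from one that stops earlier. The first two lemmas relate a change of the trail to a change of the masks, and bound the effect of the latter.

Fix a deterministic protocol that sends at most $c$ bits on every input, whether or not the promise holds. View each input as a vector in $\R^d$, where $d=n|\mathcal E|$. We allow real inputs by having each player round every entry to the nearest integer in $[-\ell^7,\ell^7]$. For $Y_1,\ldots,Y_n\in\R^d$, let $P(Y_1,\ldots,Y_n)$ be the law of the transcript when player $i$ gets $Y_i+Z_i$, with independent standard Gaussian vectors $Z_i$. Throughout the two lemmas $Y_1,\ldots,Y_n$ are fixed, and
\[
P_R=P(Y_1+R,\ldots,Y_n+R)\qquad(R\in\R^d).
\]
We write $\TV$ for total variation distance.

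\begin{lemma}\label{lem:paste}
Let $Q=P(Y_1+R+U_1,\ldots,Y_n+R+U_n)$. For every set $\mathcal S$ of transcripts,
\[
Q(\mathcal S)\le n\Big(P_R(\mathcal S)+\sum_{p=1}^n\TV(P_R,P_{R+U_p})\Big).
\]
\end{lemma}

\begin{proof}
Define $Q_t$ like $Q$, but with $U_{i+t}$ in place of $U_i$, taking indices modulo $n$. The inputs leading to a transcript $\omega$ form a product set, so its probability is a product of one factor for each player. Hence $\prod_tQ_t(\omega)=\prod_pP_{R+U_p}(\omega)$. By the AM--GM inequality,
\[
\frac1n\sum_tQ_t(\omega)\ge\min_pP_{R+U_p}(\omega)\ge P_R(\omega)-\sum_p\big(P_R(\omega)-P_{R+U_p}(\omega)\big)_+ .
\]
Sum over $\omega\notin\mathcal S$, pass to complements, and use $Q(\mathcal S)\le\sum_tQ_t(\mathcal S)$.
\end{proof}

The matrix in the next lemma is the Fisher information of the transcript. The bound on its trace is of the kind proved in \cite{BHO20}.

\begin{lemma}\label{lem:fisher}
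There are matrices $J(R)$ with $0\preceq J(R)\preceq nI$ and $\tr J(R)\le2nc$ such that, for all $R$ and $U$,
\[
\TV(P_R,P_{R+U})\le\int_0^1\sqrt{U^\top J(R+\lambda U)\,U}\;d\lambda .
\]
\end{lemma}

\begin{proof}
Let $Z=\sum_iZ_i$, a Gaussian vector with covariance $nI$. Discard the transcripts of probability zero, which are the same for all $R$. For the others put $z_\omega=\E[Z\mid\omega]$, and let $J(R)=\sum_\omega P_R(\omega)z_\omega z_\omega^\top$. Jensen's inequality gives $J(R)\preceq nI$. For any vector $v$ it also gives
\[
e^{\langle v,z_\omega\rangle}\le\E[e^{\langle v,Z\rangle}\mid\omega]\le e^{n\|v\|^2/2}/P_R(\omega).
\]
Taking $v=z_\omega/n$ yields $\|z_\omega\|^2\le2n\ln(1/P_R(\omega))$. There are at most $2^c$ transcripts, so $\tr J(R)\le2nc$.

Differentiating the Gaussian densities shows that $\nabla_RP_R(\omega)=P_R(\omega)z_\omega$. By Cauchy--Schwarz, $\sum_\omega|\langle U,\nabla_RP_R(\omega)\rangle|\le\sqrt{U^\top J(R)U}$. Integrate along the segment from $R$ to $R+U$.
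\end{proof}

We now describe the hard distribution. Let $\rho_0=0$, and let $\rho_1,\ldots,\rho_T$ be independent and uniform in $\{0,\ldots,m-1\}$. \emph{Stage $t$} consists of the edges between layers $(t-1)\ell$ and $t\ell$. Let $\chi_t$ be the indicator of the unique path from $((t-1)\ell,\rho_{t-1})$ to $(t\ell,\rho_t)$. It has $\ell$ edges, and for $t\ge2$ it uses each edge of stage $t$ with probability $1/(2m)$. Choose $t^*$ uniformly in $\{2,\ldots,T\}$ and define
\[
\chi^{\rm long}=\sum_t\chi_t,\qquad\chi^{\rm short}=\sum_{t<t^*}\chi_t,\qquad\chi^{\rm broken}=\sum_{t\ne t^*}\chi_t .
\]
The first two are trails. Independently, draw the masks $R\in\R^d$ with density proportional to $\exp(-\|R\|_1/(K\ell))$.

For $v\in\R^{\mathcal E}$, let $\iota_pv\in\R^d$ equal $Kv$ on the $p$th copy of $\mathcal E$ and zero elsewhere. The \emph{input for $\chi$} gives player $i$ the vector $\iota_i\chi+R+Z_i$. We write $P^\chi_R$ and $J^\chi(R)$ for the objects above with $Y_i=\iota_i\chi$.

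\begin{lemma}\label{lem:shift}
Suppose $c\le T/\ell^{10}$. Let $\chi$ be either $\chi^{\rm long}$ or $\chi^{\rm short}$, and let $U=\iota_p(\chi^{\rm broken}-\chi)$ for any $p$. Then $\E\,\TV(P^\chi_R,P^\chi_{R+U})=O(\ell^{-1/2})$.
\end{lemma}

\begin{proof}
Fix $\lambda\in[0,1]$, and put $R'=R+\lambda U$ and $J=J^\chi(R')$. By Lemma~\ref{lem:fisher} it suffices to prove $\E[U^\top JU]=O(1/\ell)$. We condition on $\chi$ and $R'$, which fixes $J$. Conditioning on $R'$ reweights each possible $U$ in proportion to
\[
\exp\Big(\frac{\|R'\|_1-\|R'-\lambda U\|_1}{K\ell}\Big).
\]
This is a product of one factor for each stage on which $U$ is nonzero. Since $\|\iota_p\chi_t\|_1=K\ell$, every factor lies in $[e^{-1},e]$.

\medskip\noindent\emph{Case 1: $\chi=\chi^{\rm long}$.}
Here $U=-\iota_p\chi_{t^*}$, and each value of $t^*$ has conditional probability at most $e^2/(T-1)$. The vectors $\iota_p\chi_t$ are orthogonal, with squared norm $K^2\ell$. So the conditional expectation of $U^\top JU$ is at most
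\[
\frac{e^2}{T-1}\,K^2\ell\,\tr J=O(\ell^9c/T)=O(1/\ell).
\]

\noindent\emph{Case 2: $\chi=\chi^{\rm short}$.}
Now $\chi$ determines $t^*$, and before we condition on $R'$ the variables $\rho_{t^*},\ldots,\rho_T$ are independent and uniform. Split $U=\sum_{t>t^*}\iota_p\chi_t$ into three sums according to $t\bmod3$. Since $J\succeq0$, it suffices to bound $\E[W^\top JW]$ for each of these sums $W=\sum_{t\in\mathcal T}\iota_p\chi_t$.

Condition further on all the $\rho$'s outside the pairs $(\rho_{t-1},\rho_t)$, $t\in\mathcal T$. The pair for $t$ affects only the factors of stages $t-1,t,t+1$, and these triples of stages are disjoint. The pairs are therefore conditionally independent, and the law of each is within a factor $e^6$ of uniform. In particular, every edge is used by $W$ with probability at most $q=e^6/(2m)$. Since $W$ uses at most $T\ell$ edges, its conditional mean $\bar W$ satisfies
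\[
\|\bar W\|^2\le K^2\,q\,T\ell .
\]
For $v\in\R^{\mathcal E}$ and $t\in\mathcal T$, Cauchy--Schwarz gives $\E\langle\chi_t,v\rangle^2\le\ell q\|v\|^2$. The conditional covariance $\Sigma$ of $W$ is block diagonal over the stages, so $\Sigma\preceq K^2\ell q\,I$. Thus the conditional expectation of $W^\top JW$ is
\[
\bar W^\top J\bar W+\tr(J\Sigma)\le nK^2qT\ell+2ncK^2\ell q=O\big(\ell^9(T+c)/m\big)=O(1/\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trail}]
The answer is unique, so repetition reduces the error to $1/(10n)$ at a constant factor in cost. Suppose the resulting protocol sends $c\le T/\ell^{10}$ bits.

The inputs have $2^{O(\ell)}$ entries. A Gaussian entry exceeds $\ell/2$ in absolute value, or a mask entry exceeds $\ell^7/2$, with probability $e^{-\Omega(\ell^2)}$. So the rounded inputs for $\chi^{\rm long}$ and $\chi^{\rm short}$ satisfy the promise, with these trails, with probability $1-o(1)$. Fix the coins so that the two error probabilities sum to at most $1/(5n)+o(1)$.

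Let $\mathcal S$ be the set of transcripts whose answer lies in the last layer, and let $Q$ be the law of the transcript on the random input for $\chi^{\rm broken}$. Apply Lemma~\ref{lem:paste} with $Y_i=\iota_i\chi$ and $U_i=\iota_i(\chi^{\rm broken}-\chi)$, take expectations, and use Lemma~\ref{lem:shift}. The two choices of $\chi$ give
\[
Q(\mathcal S)\le n\Pr[\text{error on }\chi^{\rm short}]+o(1),\qquad
Q(\mathcal S^c)\le n\Pr[\text{error on }\chi^{\rm long}]+o(1).
\]
Adding them gives $1\le1/5+o(1)$, a contradiction. Hence $c>T/\ell^{10}=\Omega(m/\ell^{20})$.
\end{proof}

\section{Discussion}

Table~\ref{tab:summary} shows where the two candidate problems of \cite{BN19} now stand.

\begin{table}[h]
\centering
\small
\begin{tabular}{|l|c|l|l|}
\hline
Fairness notion & Players & Upper bound & Lower bound\\\hline\hline
$\epsilon$-perfect & $n=2$ & $O(\log^2\epsilon^{-1})$ & $\Omega(\log\epsilon^{-1})$\\
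(minimum cuts) & $n\ge3$ & $O(\epsilon^{-1}\log\epsilon^{-1})$ & $\epsilon^{-1/2}/\mathrm{polylog}(\epsilon^{-1})$ $(*)$\\\hline
$\epsilon$-envy-free & $2\le n\le5$ & $\mathrm{polylog}(\epsilon^{-1})$ \cite{BN19,HR23,MS26} & $\Omega(\log\epsilon^{-1})$\\
(connected) & $n=6$ & $O(\epsilon^{-1}\log\epsilon^{-1})$ & $\Omega(\log\epsilon^{-1})$\\
 & $n\ge7$ & $O(\epsilon^{-1}\log\epsilon^{-1})$ & $\epsilon^{-1/2}/\mathrm{polylog}(\epsilon^{-1})$ $(*)$\\\hline
\end{tabular}
\caption{Bits of communication for a fixed number of additive players. Bounds marked $(*)$ are proved here. Bounds with no mark or citation are from \cite{BN19}.}
\label{tab:summary}
\end{table}

The right exponent, between $1/2$ and $1$, is unknown, and so is the class of envy-free allocation for six players. Also, Br\^anzei and Nisan suggested that perfect allocation may be hard with any bounded number of cuts. Our proof tolerates only $\lfloor n/3\rfloor-1$ cuts beyond the minimum, so this stronger form remains open.

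\begin{open}
Is there a constant $C$ such that three players can find an $\epsilon$-perfect allocation with at most $C$ cuts using $\mathrm{polylog}(\epsilon^{-1})$ bits?
\end{open}

\end{document}
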